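\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{rems}[teo]{Remarks}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Sb}{\mathbb S}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\eps}{\varepsilon}

\title{Nondeformability of the Cayley plane\\ and limits of Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture going back to Kodaira and Spencer says that a compact complex manifold which is a limit of copies of an irreducible Hermitian symmetric space of compact type is isomorphic to that space. We prove it, with no K\"ahler hypothesis, for the Cayley plane $E_6/P_1$, the spinor tenfold and the Grassmannian $\Gr(3,6)$.

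For all spinor varieties, all Grassmannians $\Gr(k,2k)$ and $E_7/P_7$, we show that a counterexample would contain a subvariety of small codimension covered by rational curves homologous to zero.

The K\"ahler class is replaced by a positive definite quadratic form on the splitting types of rational curves, which comes from the second Chern character.
\end{abstract}

\section*{Introduction}

Let $S$ be a flag variety of a complex reductive group. Its small deformations are trivial \cite{Bo}. Jansou \cite{Ja} showed that the same holds for most of the affine cones over $S$, and that the invariant deformations of these cones all come from simple Jordan algebras. He also observed that the projective translates of $S$ form an open subset of the Hilbert scheme.

We study the opposite problem. Call \emph{limit of $S$} the central fibre of a proper holomorphic submersion over a disc whose other fibres are isomorphic to $S$. Following Kodaira and Spencer \cite{KS}, it is conjectured that an irreducible Hermitian symmetric space of compact type is its own only limit (see the introduction of \cite{HM1}).

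Siu \cite{Si} proved this for projective spaces, and Hwang \cite{Hw} for quadrics. Hwang and Mok \cite{HM1} proved it in general when the limit is K\"ahler. They extended their theorem to the flag varieties of Picard number one \cite{HM2}, where there is one exception \cite{PP}. The recent paper \cite{RW} recalls the state of the question.

Without a K\"ahler class, the limit is only a Moishezon manifold. Such a manifold can contain curves of zero or negative degree even when $b_2=1$ \cite{Ko1}. A line of $S$ may then break in the limit, bend-and-break need not lower degrees, and it is not clear that the limit contains any line.

We will overcome this for spaces whose second Chern character is proportional to $c_1^2$. That relation is topological, so it persists on the limit, where it gives a quadratic identity on every ruled surface. We will use the identity to show that the limit is covered by lines with the expected normal bundle, and that a pencil of such lines can only split off curves of degree zero. When this does not happen, the limit is $S$.

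We will then exclude these curves of degree zero for $\Gr(3,6)$, for the spinor tenfold, and for the Cayley plane, which is the variety of rank one elements of the exceptional Jordan algebra. We have not been able to exclude them for the other spaces considered here, so for those the conjecture is reduced but not proved.

The plan of recovering $S$ from the tangent directions of lines through a general point is that of Hwang and Mok \cite{HM1}. Lemma \ref{osc} rests on Mok's observation that the second fundamental form of this variety of directions is constant along a line \cite{Mo}. The second Chern character was applied to families of rational curves on Fano manifolds by de Jong and Starr \cite{dJS} and by Araujo and Castravet \cite{AC}.

\section{A class of Hermitian symmetric spaces}

\subsection{Notation and main result}

Let $S$ be one of the spaces in the table below, where $\Sb_k$ is the spinor variety of $\operatorname{Spin}(2k)$. Let $n$ be its dimension, $r$ its index and $h$ the ample generator of $H^2(S,\Z)$. The lines through a point of $S$ form a variety $C\subset\Pb^{n-1}$ of dimension $p=r-2$.
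$$
\begin{array}{c|l|c|c|c|c|c}
 & S & n & r & \kappa & j & C\\ \hline
(S1)&\Gr(k,2k),\ k\ge3 & k^2 & 2k & 1 & k-1 & \Pb^{k-1}\times\Pb^{k-1}\\
(S2)&\Sb_k,\ k\ge5 & k(k-1)/2 & 2k-2 & 2 & k-3 & \Gr(2,k)\\
(S3)&E_6/P_1 & 16 & 12 & 3 & 3 & \Sb_5\\
(S4)&E_7/P_7 & 27 & 18 & 4 & 5 & E_6/P_1
\end{array}
$$
The numbers $\kappa$ and $j$ are defined by
\begin{equation}\label{chern}
\ch_2(T_S)=\kappa h^2,\qquad j=r/2-\kappa .
\end{equation}
In cases (S1) and (S2), $\ch_2$ is computed from the tautological bundles. In cases (S3) and (S4) we have $b_4(S)=1$, and $\kappa+p/2$ is the index of $C$ by \cite{AC}. In all cases
\begin{equation}\label{ineq}
r\ge4\kappa,\qquad r^2\ge3\kappa n .
\end{equation}

We use three classical facts about $C$. Two general points lie on a smooth conic in $C$. The second osculating space at any point is the ambient space. In cases (S2), (S3), (S4), the variety $C'\subset\Pb^{p-1}$ of lines through a point of $C$ is $\Pb^1\times\Pb^{k-3}$, $\Gr(2,5)$, $\Sb_5$ respectively, and its secant variety is $\Pb^{p-1}$.

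Fix a proper holomorphic submersion $\Xc\to\Delta$ over a disc with coordinate $t$, whose fibres over $t\ne0$ are isomorphic to $S$. Let $X$ be the fibre over $0$.

\begin{teo}\label{main}
(a) Either $X$ is isomorphic to $S$, or $X$ contains a subvariety of codimension $c$, with $2\le c\le j-1$, whose general point lies on a rational curve homologous to zero.

(b) If $S$ is $\Gr(3,6)$, the spinor tenfold $\Sb_5$ or the Cayley plane $E_6/P_1$, then $X$ is isomorphic to $S$.
\end{teo}

\begin{rems}
(1) For the spaces in (b), if one fibre of a family of compact complex manifolds over a connected manifold is $S$, then all fibres are. Indeed the fibres with $H^1(T)=0$ lie over a Zariski open set, over which the family is locally trivial, and the theorem applies to discs through the remaining points.

(2) In the two infinite series, the codimension in (a) is less than $k$, whereas $n$ is of order $k^2$.

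(3) The method does not apply to $\Gr(k,N)$ with $2\le k<N/2$, for which $\ch_2$ is not a multiple of $h^2$.
\end{rems}

\subsection{Preliminaries}

The family is differentiably trivial. Hence $H^2(X,\Z)=\Z h$, $c_1(X)=rh$, and (\ref{chern}) holds on $X$. Degrees of curves are measured with $h$. A curve is homologous to zero exactly when its degree is zero.

The \emph{type} of a map $f:\Pb^1\to X$ is the vector $a=(a_1\ge\dots\ge a_n)$ such that $f^*T_X=\bigoplus\Oc(a_i)$. A nonconstant $f$ is \emph{free} if $a_n\ge0$. It then has positive degree, its deformations in $\Xc$ are smooth over $\Delta$, and a general deformation in $X$ avoids any given subvariety of codimension two. Every rational curve through a very general point of a complex manifold is free. We refer to \cite{Ko2} for these facts.

A \emph{line} is a rational curve of degree one. It is \emph{standard} if its type is $(2,1^p,0^{n-p-1})$.

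Let $\K$ be the algebraically closed field of convergent Puiseux series in $t$. We freely shrink $\Delta$ and extract roots of $t$; neither changes $X$.

\begin{lem}\label{prel}
(a) There is a bimeromorphic map $S\times\Delta\dashrightarrow\Xc$ which is an isomorphism over $t\neq0$.

(b) The manifold $X$ is Moishezon and contains free curves. We have $\operatorname{Pic}X=\Z$, and $H^0(X,\Omega^i)=0$ for $i>0$.

(c) There is a closed analytic subset $Z_0\subset X$ of codimension at least two containing every irreducible curve of degree $\le0$.
\end{lem}

\begin{proof}
(a) The direct image of $K_{\Xc/\Delta}^{-1}$ gives a meromorphic map to some $\Pb^N\times\Delta$, which embeds the fibres over $t\ne0$ anticanonically. The image defines a $\K$-point of the orbit of $S$ in the Hilbert scheme. This point lifts to $\operatorname{PGL}_{N+1}(\K)$.

(b) By semicontinuity $-K_X$ is big, so $X$ is Moishezon. Its Hodge numbers add up to its Betti numbers, so by semicontinuity they are those of $S$. By (a), the limit of a line meeting a section of $\Xc$ is a connected union of rational curves. Thus $X$ is covered by rational curves.

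(c) Let $\mu:X'\to X$ be a modification with $X'$ smooth and projective, which is an isomorphism off a set $Z_0$ of codimension at least two. Let $A$ be very ample on $X'$. If $\Gamma\not\subset Z_0$ is an irreducible curve, the image of some member of $|A|$ meets $\Gamma$ without containing it, so $\mu_*A\cdot\Gamma>0$. Taking $\Gamma$ free shows that $\mu_*A$ is a positive multiple of $h$.
\end{proof}

By (a), algebraic constructions on $S_\K$ give meromorphic maps to $\Xc$. By (b), $X$ is an algebraic space, and the families of curves and surfaces in $X$ that we consider are algebraic.

\subsection{A quadratic form on types}

For $x,y\in\mathbb R^n$ put
$$\deg x=\frac1r\sum x_i,\qquad \langle x,y\rangle=\sum x_iy_i-2\kappa\deg x\deg y,\qquad |x|^2=\langle x,x\rangle .$$
By Cauchy--Schwarz and (\ref{ineq}), $\sum x_i^2\ge3\kappa(\deg x)^2$. So this form is positive definite, and
\begin{equation}\label{cs}
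|x|^2\ge\kappa(\deg x)^2 .
\end{equation}
Write $b\preceq a$ if $b_1+\dots+b_i\le a_1+\dots+a_i$ for all $i$, with equality for $i=n$. Then $\langle o,b\rangle\le\langle o,a\rangle$ for every nonincreasing vector $o$.

\begin{lem}\label{num}
Let $x\in\Z^n$ have integral degree $e$.

(a) If $e\ne0$, then $|x|^2\ge2j$. Equality implies $|x_i|\le1$ for all $i$.

(b) Let $y\in[0,2]^n$ have degree $\theta$, with $0<\theta\le1$. Then $\langle x,x-y\rangle\ge0$. Equality implies either that $e=0$ and all $x_i\in\{0,y_i-1\}$, or that $e=\theta=1$ and all $x_i\in\{1,y_i\}$.
\end{lem}

\begin{proof}
(a) We may assume $e>0$. From $x_i^2\ge x_i$ we get
$$|x|^2\ge e(r-2\kappa e)=2j+(e-1)\bigl(r-2\kappa(e+1)\bigr).$$
This settles the cases $e=1$ and $r>2\kappa(e+1)$. Otherwise $|x|^2\ge\kappa e^2\ge2\kappa e\ge2j$. Equality then forces $e=2$, $r=6\kappa$, $r^2=3\kappa n$ and all $x_i$ equal, so $x_i=1$.

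(b) Put $e'=\max(e,\theta-e)$. We have $x_i(x_i-y_i+1)\ge0$ and $(x_i-1)(x_i-y_i)\ge0$. Summing the first inequalities if $e\le0$, and the second ones if $e\ge1$, gives
$$\langle x,x-y\rangle\ge(e'-\theta)(r-2\kappa e').$$
This proves the assertion when $r>2\kappa e'$. If $r\le2\kappa e'$, then $e'\ge2$ by (\ref{ineq}). Using (\ref{cs}) and $|y|^2\le2r\theta-2\kappa\theta^2$, we find
$$\langle x,x-y\rangle=|x-y/2|^2-|y|^2/4\ge\kappa\bigl((e'-\theta)^2-\theta^2/4\bigr)>0.\qedhere$$
\end{proof}

Let $\Sigma$ be a $\Pb^1$-bundle over a smooth projective curve. Let $g:\Sigma\dashrightarrow X$ be meromorphic, of type $o$ on the general fibre. On the generic fibre, choose a filtration of $g^*T_X$ with successive quotients $\Oc(o_1),\dots,\Oc(o_n)$. After a sequence of blow-ups of points, $g$ is holomorphic and the filtration extends by subbundles $F_i$.

Let $\Lambda_i$ be the class of $F_i/F_{i-1}$. For a curve class $N$ on the blown-up surface, put $\Lambda\cdot N=(\Lambda_i\cdot N)\in\Z^n$. The degree of this vector is the degree of $g_*N$, so it is an integer. Let $E_\alpha$ be the total transforms of the exceptional curves, and put $m_\alpha=\Lambda\cdot E_\alpha$. Relation (\ref{chern}) reads
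\begin{equation}\label{rel}
\sum\Lambda_i^2-\frac{2\kappa}{r^2}\Bigl(\sum\Lambda_i\Bigr)^2=0 .
\end{equation}

\begin{lem}\label{ruled}
(a) A smooth rational curve $N$ such that all entries of $\Lambda\cdot N$ are $\le1$ is contracted by $g$.

(b) Suppose that the base is $\Pb^1$. Let $s$ be a section with $s^2=\nu$, near which $g$ is holomorphic, and let $a$ be the type of $g|_s$. Let $b$ be the product of $\Lambda$ with the total transform of $s$. Then $b\preceq a$ and
$$\nu|o|^2+\sum|m_\alpha|^2=2\langle o,b\rangle .$$
\end{lem}

\begin{proof}
(a) The differential $\Oc(2)\to g^*T_X|_N$ is zero.

(b) A class on $\Sigma$ of degree $o_i$ on the fibres and $b_i$ on $s$ has square $2o_ib_i-\nu o_i^2$, so the equality is (\ref{rel}). Near $s$, the subbundle $F_i$ defines a saturated subsheaf of $g^*T_X$ on $\Sigma$, whose determinant has degree $b_1+\dots+b_i$ on $s$. This determinant maps to $\bigwedge^ig^*T_X$ with isolated zeros. Hence $b\preceq a$.
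\end{proof}

\section{Lines on the limit}

In this section we show that $X$ is covered by standard lines.

\subsection{Ruled surfaces along a curve}

Let $f:\Pb^1\times\Delta\to\Xc$ be a family of rational curves over $\Delta$. A \emph{line field of degree $\nu$} along $f$ is an embedding of bundles $\eta:\Oc(\nu)\to f_\K^*T_S$ whose values are tangent to lines of $S$. These lines form a ruled surface over $\K$, in which $f_\K$ is a section of self-intersection $\nu$. When $\nu>0$, this configuration survives in the limit.

\begin{lem}\label{field}
Let $\eta$ be a line field of degree $\nu>0$. There are a $\Pb^1$-bundle $\Sigma\to\Pb^1$, a section $s$ with $s^2=\nu$, and a meromorphic map $g:\Sigma\dashrightarrow X$ such that:
\begin{itemize}
\item $g$ is holomorphic near $s$, and $g|_s=f_0$;
\item $g$ is nonconstant on the general fibre;
\item the derivative of $g$ along the fibres, on $s$, is the value at $t=0$ of $t^\eps\eta$ for some $\eps\in\mathbb Q$.
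\end{itemize}
\end{lem}

\begin{proof}
Let $u$ be the coordinate on $\Pb^1$. Over the two usual charts, the ruled surface over $\K$ has fibre coordinates $w,w'$ vanishing on the section, with
$$1/w'=u^\nu/w+e(u),\qquad e(u)=e_1u+\dots+e_{\nu-1}u^{\nu-1}\in\K[u].$$
Dividing both coordinates by $t^\eps$ replaces $e$ by $t^\eps e$. Let $\eps_1\ge-\infty$ be the least $\eps$ for which $t^\eps e$ is holomorphic. For each rational $\eps\ge\eps_1$ we get a $\Pb^1$-bundle over $\Pb^1\times\Delta$ with a section $s$, and a meromorphic map $g_\eps$ from it to $\Xc$.

Let $\Sigma_\eps$ be its fibre over $t=0$. The complement of $s$ in $\Sigma_\eps$ is a torsor under $\Oc(-\nu)$, which is trivial exactly when $\eps>\eps_1$. So if $\eps>\eps_1$, the only complete curve disjoint from $s$ is $\{w=\infty\}$. If $\eps=\eps_1$, there is none.

Fix a very general $u_0$, and consider the line over $u_0$. Take a semistable model of it on which the map to $\Xc$ is holomorphic and the sections $w=0$, $w=\infty$ are disjoint. Follow the chain of components of the special fibre from $w=0$ to $w=\infty$. Stop at the first component which is not contracted, or which carries a side branch that is not contracted. It corresponds to a rational number $\eps_0$. For $\eps\ge\eps_0$, the rescaled map on this line is holomorphic at $w=t=0$. For $\eps=\eps_0$, it is nonconstant at $t=0$ or has an indeterminacy point with $w\ne\infty$.

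Take $\eps=\max(\eps_0,\eps_1)$. The Taylor coefficients of $g_\eps$ in $w$ are holomorphic functions of $(u,t)$ for $t\neq0$. They have no singularity at $t=0$ when $u=u_0$. Since $u_0$ is very general, they extend across $t=0$ near $u_0$, and hence along all of $\Pb^1$. By Lemma \ref{hartogs}, $g_\eps$ is holomorphic near $s$.

Suppose that $g_\eps$ contracts the general fibre of $\Sigma_\eps$. The fibres have degree one for $t\ne0$, so there is an indeterminacy point over $u_0$. If $\eps>\eps_1$, there is one with $w\ne\infty$. As $u_0$ is very general, the indeterminacy locus contains a curve disjoint from $s$, which differs from $\{w=\infty\}$ if $\eps>\eps_1$. This is impossible.
\end{proof}

\subsection{Existence of lines}

\begin{prop}\label{lines}
The manifold $X$ contains free lines.
\end{prop}

\begin{proof}
Choose a free curve $f_0$ whose type $a$ has minimal norm. Small deformations do not increase the norm, so we may take $f_0$ very general in its family. Then $f_0$ avoids $Z_0$, and infinitely many of its points are very general in $X$. Suppose that its degree $d$ is at least $2$, and extend $f_0$ to a family $f$ over $\Delta$.

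The type of $f_\K$ on $S$ has an entry $\ge3$ or two entries equal to $2$. In cases (S3) and (S4), this is because $rd>n+1$. In case (S1) its entries are the sums $x_i+y_l$, and in case (S2) the sums $z_i+z_l$ with $i<l$. Here $x_i,y_l,z_i\ge0$, $\sum x_i=\sum y_l=d$ and $\sum z_i=2d$, and the claim follows.

By \cite{Gr}, the structure group of $f_\K^*T_S$ reduces to a maximal torus of the Levi subgroup. The isotropy representation is minuscule, so each weight space gives a line field. Let $\nu\geq 2$ be the largest of their degrees. If $\nu=2$, two weights of degree $2$ span an edge of the weight polytope. They differ by a root, so all combinations of the two weight vectors are tangent to lines. We then have a two-dimensional $\K$-space of line fields of degree $2$. In this space we choose $\eta$, holomorphic in $t$, whose value at $t=0$ is not in $\C\,df_0$. If $\nu\ge3$, we take any line field of degree $\nu$.

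Apply Lemma \ref{field}. The general fibre of $\Sigma$ is a free curve, so its type satisfies $|o|\ge|a|$. Lemma \ref{ruled} gives
$$\nu|o|^2+\sum|m_\alpha|^2=2\langle o,b\rangle\le2\langle o,a\rangle\le2|o|^2 .$$
Hence $\nu=2$, $o=a$, $\langle o,b\rangle=\langle o,a\rangle$, and all $m_\alpha$ vanish. By Lemma \ref{ruled}(a), $g$ is holomorphic on $\Sigma$. Let $\varphi$ be the class of a fibre. There are two cases.

If $\Sigma=\Pb^1\times\Pb^1$, the curves of class $s-\varphi$ have degree zero and meet $s$. By Lemma \ref{prel}(c) they are contracted. So $g$ is $f_0$ composed with the second projection, and its derivative along the fibres is a nonzero multiple of $df_0$. This contradicts the choice of $\eta$.

Otherwise $\Sigma$ is the Hirzebruch surface $\mathbb F_2$. The equality $\langle o,b\rangle=\langle o,a\rangle$ shows that the $F_i$ with $o_i>o_{i+1}$ induce on $s$ the Harder--Narasimhan filtration of $f_0^*T_X$. The other $F_i$ are at our disposal. Choose them so that the quotients on $s$ are the $\Oc(a_i)$. The $m_\alpha$ still vanish, so now $b=a$. On the negative section, of class $s-2\varphi$, the vector $\Lambda$ has value $-a$. This section is therefore contracted, although its degree is $-d\ne0$.
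\end{proof}

\subsection{The type of a general line}

\begin{prop}\label{standard}
In every irreducible component of the space of free lines on $X$, the general member is standard.
\end{prop}

\begin{proof}
Let $f$ be general, of type $a$, and suppose that it is not standard. Put $q=a_1\ge2$ and fix general points $u_1,\dots,u_q\in\Pb^1$. By generic smoothness, the maps near $f$ which agree with $f$ at these points form a manifold of dimension $h^0(f^*T_X(-q))$. This dimension is at least $1$, and at least $2$ if $q=2$. So there are a smooth projective curve $B$ and a meromorphic map
$$g:\Pb^1\times B\dashrightarrow X$$
with two-dimensional image, of type $a$ on the general fibre, having $f$ as a fibre and contracting each $\{u_l\}\times B$.

Use the notation of \S1.3. Let $y$ be the value of $\Lambda$ on a general curve $\{u\}\times B$. Let $A_l$ be the set of blow-ups centred on the strict transform of $\{u_l\}\times B$. The sets $A_l$ are disjoint; let $A$ be their union. The bundle $g^*T_X$ is trivial on that strict transform, so $y-\sum_{A_l}m_\alpha\preceq0$. By (\ref{rel}), and averaging over $l$,
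$$\sum_\alpha|m_\alpha|^2=2\langle a,y\rangle\le\sum_{\alpha\in A}\langle2a/q,m_\alpha\rangle .$$
Lemma \ref{num}(b), applied with the vector $2a/q$, gives $m_\alpha=0$ for $\alpha\notin A$, and $\langle m_\alpha,m_\alpha-2a/q\rangle=0$ for $\alpha\in A$.

If $q\ge3$, all $m_\alpha$ have degree zero, and so does $y$. The general curve $\{u\}\times B$ is then contracted by Lemma \ref{prel}(c), which is absurd.

Let $q=2$. The set of integral vectors $x$ of integral degree with $\langle x,x-a\rangle=0$ contains $0$ and the $m_\alpha$, and it is stable under $x\mapsto a-x$. In each fibre, the blow-ups in $A_1$ and in $A_2$ form two chains. So for every component $N$ of a fibre, $\Lambda\cdot N$ is the difference of two vectors of this set. By the description in Lemma \ref{num}(b), such a difference has degree one or has all its entries $\le1$.

Thus each fibre has exactly one component that is not contracted, and it has multiplicity one. Blowing down the others gives a $\Pb^1$-bundle with a generically finite morphism to $X$ which contracts two disjoint sections. Both sections have negative self-intersection, whereas the two self-intersections add up to zero.
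\end{proof}

\section{Planes on the limit}

We now study how standard lines break in a pencil, and deduce part (a) of the theorem.

\subsection{Exceptional curves of a plane}

Fix a point $0\in\Pb^2$. A \emph{plane} is a meromorphic map $g:\Pb^2\dashrightarrow X$ which is a holomorphic immersion near $0$, and whose restriction to a general line through $0$ is a standard line. It is \emph{regular} if it is holomorphic. A pointed standard line \emph{lies in} the plane if it is the restriction of $g$ to a line through $0$ containing no indeterminacy point.

\begin{prop}\label{plane}
Let $g$ be a plane.

(a) All exceptional curves of a resolution of $g$ have degree zero.

(b) The map $g$ has at most $j/3$ indeterminacy points.

(c) If $g$ is not regular, the second alternative of Theorem \ref{main}(a) holds.
\end{prop}

\begin{proof}
Blow up $0$, and apply Lemma \ref{ruled}(b) to the exceptional section $s$. Here $\nu=-1$, $a=0$ and $|o|^2=2j+2$. Near $s$, the subsheaf $F_1$ is the tangent bundle of the fibres, so $b_1=-1$. Hence $\langle o,b\rangle=b_1+(b_1+\dots+b_{p+1})\le-1$, and
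\begin{equation}\label{budget}
\sum|m_\alpha|^2\le2j .
\end{equation}

Suppose that some $m_\alpha$ has nonzero degree. By Lemma \ref{num}(a), its entries are at most $1$ and all the other $m_\beta$ vanish. The corresponding irreducible exceptional curve is then contracted by Lemma \ref{ruled}(a), but has nonzero degree. This contradiction proves (a).

Let $z$ be an indeterminacy point, and put $w(z)=\frac12\sum|m_\alpha|^2$, summed over the blow-ups above $z$. Some exceptional curve $N$ above $z$ is not contracted. Its class has the form $E_\alpha-\sum E_\beta$. The entries of each $m_\beta$ add up to zero, so
$$h^0\bigl(N,g^*T_X(-1)\bigr)\le\sum_i\max(0,\Lambda_i\cdot N)\le w(z).$$

The deformations of $g|_N$ as a map to $\Xc$ form a space of dimension at least $\chi(N,g^*T_\Xc)=n+1$. They all lie in $X$, since $S$ has no curve of degree zero. Those which fix the image of a given point form a space of dimension at most $w(z)$. So these curves sweep out a subvariety of $X$ of codimension $c\le w(z)-1$. By Lemma \ref{prel}(c), $c\ge2$. Thus $w(z)\ge3$, while $\sum_zw(z)\le j$ by (\ref{budget}). This proves (b) and (c).
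\end{proof}

\subsection{Lines through a very general point}

Let $x\in X$ be very general, and let $\sigma$ be a section of $\Xc$ through $x$. Let $\Lc$ be the space of lines in the fibres of $\Xc$, pointed at $\sigma$ and immersed at the marked point. It is smooth over $\Delta$, and its fibres over $t\ne0$ are isomorphic to $C$. The fibre $\Lc_0$ need not be compact or connected. By Propositions \ref{lines} and \ref{standard}, it is nonempty and the standard lines are dense in it.

Let $\tau:\Lc\to\Pb(\sigma^*T_{\Xc/\Delta})$ be the tangent map. Let $\Nc$ be the normalization of the closure of its image; it is projective over $\Delta$. At a standard line $\tau$ is an immersion, so the standard lines form an open subset of $\Nc$. Distinct components of $\Lc_0$ give distinct components of $\Nc_0$.

Choose fibre coordinates $\xi$ centred on $\sigma$, and a linear form $\lambda$. A pointed line $f$ on whose tangent $\lambda$ is nonzero has a unique \emph{normalized parametrization}, defined by
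$$\lambda(\xi(f(w)))=w+O(w^3).$$
We write $c_1,c_2,\dots$ for the Taylor coefficients of $\xi\circ f$. On the set $\{\lambda\ne0\}$, they are holomorphic on $\Lc$, and the normalized parametrizations form a meromorphic family over $\Nc$. Changing $\lambda$ changes $w$ by a homography depending holomorphically on $c_1$ and $c_2$.

For a standard line $v\in\Lc_0$, let $\operatorname{Osc}(v)\subset T_xX$ be the second osculating space of the branch of $\tau(\Lc_0)$ given by $v$. A \emph{family of lines} will mean an irreducible component of the space of pointed free lines on $X$.

\begin{lem}\label{osc}
Let $D$ be a meromorphic distribution on $X$. Suppose that $\operatorname{Osc}(v)$ is the fibre of $D$ at the marked point, for the general member $v$ of some family of lines. Then $D=T_X$.
\end{lem}

\begin{proof}
Let $f$ be a general line of the family, and let $T^+=\Oc(2)\oplus\Oc(1)^p\subset f^*T_X$. As the marked point moves along $f$, the fibres of $T^+$ are the affine tangent spaces of the branches. Their second fundamental forms define a homomorphism
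$$S^2\bigl(T^+/\Oc(2)\bigr)\otimes\Oc(-2)\longrightarrow f^*T_X/T^+$$
between trivial bundles. Its cokernel is trivial, and it equals $f^*(T_X/D)$ because $f$ avoids the singular locus of $D$. Since $\operatorname{Pic}X=\Z$, the annihilator of $D$ has trivial determinant. If $D\ne T_X$, this gives a nonzero holomorphic form of positive degree, contrary to Lemma \ref{prel}(b).
\end{proof}

\begin{lem}\label{lift}
Let $\Qc$ be the normalization of the closure in $\Nc$ of a smooth rational curve of $\Lc_\K$. Suppose that each component of $\Qc_0$ meets the standard locus. Let $B$ be a component mapped isomorphically onto a line of $\Pb(T_xX)$. Then the lines parametrized by $B$ form a plane. If this plane is regular, the map $\Qc\dashrightarrow\Lc$ is holomorphic near $B$.
\end{lem}

\begin{proof}
The $c_i$ are holomorphic in codimension one on $\Qc\cap\{\lambda\neq0\}$, so they are holomorphic there. Work near a point $b\in B$, and consider the meromorphic family of normalized parametrizations. Take a resolution $\Qc'\to\Qc$ over which its graph has one-dimensional fibres. By Lemma \ref{hartogs}, the map $\Qc'\times\Pb^1\dashrightarrow\Xc$ is holomorphic near $w=0$.

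Restrict to $B$ and glue the charts. We obtain a $\Pb^1$-bundle over $B$ whose section $w=0$ has normal bundle $\tau^*\Oc(-1)$. The map to $X$ is holomorphic near this section and contracts it to $x$. Blowing down the section gives a plane.

Suppose that the plane is regular, and let $f_b$ be its line over $b$. At all points $q\in\Qc'$ above $b$, the germ at $w=0$ is that of $f_b$. So the cycle of $\Pb^1\times\Xc$ attached to $q$ is the graph of $f_b$ plus an effective cycle $R_q$. This cycle depends continuously on $q$. It is zero on the strict transform of $B$, because the plane is regular.

The zero cycle is isolated in the cycle space, and the fibre of $\Qc'$ over $b$ is connected. Hence all $R_q$ vanish. The map $\Qc'\times\Pb^1\dashrightarrow\Xc$ thus has no indeterminacy above $b$. It defines a holomorphic map to $\Lc$ which is constant on the fibre over $b$, and so descends to $\Qc$.
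\end{proof}

\subsection{The case where the planes are regular}

Call a family of lines \emph{regular} if its very general member lies only in regular planes. Irregular planes form countably many algebraic families. So in a family of lines which is not regular, the general member lies in an irregular plane.

\begin{prop}\label{regular}
If some family of lines is regular, then $X\simeq S$.
\end{prop}

\begin{proof}
Let $L$ be a component of $\Lc_0$ belonging to this family. Let $v\in L$ be very general, and let $\tilde v$ be a section of $\Lc$ through $v$.

\emph{Step 1: $\Lc_0=L$.} Suppose that $v'$ is a standard point of another component. General sections through $v$ and $v'$ are joined by a smooth conic of $\Lc_\K$. The special fibre of its normalized closure $\Qc$ is connected, has degree two, and passes through $v$ and $v'$. These are smooth points of different components of $\Nc_0$. Hence $\Qc_0=B\cup B'$, with $v\in B$, $v'\in B'$ and both curves of degree one. By Lemma \ref{lift}, a neighbourhood of $B$ maps to $\Lc$. So an open part of $B'$ maps to $L$, a contradiction.

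\emph{Step 2: the lines of $\Lc$ through $\tilde v$.} Let $\Lc'$ be the space of curves in the fibres of $\Lc$ which meet $\tilde v$ and are mapped by $\tau$ isomorphically onto lines. These curves are free, so $\Lc'$ is smooth over $\Delta$. Since $\tau$ is an immersion at $v$, such a curve is determined by its tangent, and its normal bundle is a subsheaf of a sum of copies of $\Oc(1)$. So the tangent map $\Lc'\to\Pb^{p-1}\times\Delta$ is an injective immersion.

It follows that $\Lc'$ is open in the normalization of the closure of its image. By Lemma \ref{lift}, every $\K$-point of $\Lc'$ has a limit in $\Lc'$. Therefore $\Lc'$ is a smooth family of closed subvarieties of $\Pb^{p-1}$.

We claim that $\Lc'_0$ is projectively equivalent to the other fibres. In case (S1), it consists of two disjoint linear spaces, as required. In cases (S3) and (S4), it is isomorphic to $C'$ by the theorem of Hwang and Mok on projective limits \cite[Theorem 1]{HM1}. In case (S2), its dimension and degree are $k-2$, and $h^0(\Oc(1))\ge2k-4$. It is thus a smooth variety of minimal degree, hence a scroll \cite{Fu}, and so the Segre variety $\Pb^1\times\Pb^{k-3}$. In these three cases $\Lc'_0$ is an isomorphic linear projection of $C'$. Since the secant variety of $C'$ is $\Pb^{p-1}$, the projection is a projective equivalence.

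\emph{Step 3: some isomorphism $\Lc_\K\simeq C_\K$ extends to a local isomorphism from $\Lc$ to $C\times\Delta$ at $v$.} The cones of directions of lines in the fibres of $\Lc$ vary meromorphically, hence holomorphically near the very general point $v$. By Step 2, they are all projectively equivalent near $v$. In cases (S2) to (S4) we conclude by Lemma \ref{cone}.

In case (S1), the two rulings extend to transverse foliations near $v$. So $\Lc$ is locally the product over $\Delta$ of the two leaves through $\tilde v$. Each leaf is open in the closure of a linear space, which is $\Pb^{k-1}\times\Delta$. For $t\neq0$ this is the product decomposition of $C$.

\emph{Step 4.} Write $C\subset\Pb(V)$. Through the isomorphism of Step 3, $\tau$ is given by a linear map $A(t):V\to\sigma^*T_{\Xc/\Delta}$. We scale it to be holomorphic and nonzero at $t=0$. The second osculating spaces of $C$ equal $V$, so $\operatorname{Osc}$ equals the image of $A(0)$ at the general point of $L$. By Step 1, this subspace depends only on $x$, and so it defines a meromorphic distribution. By Lemma \ref{osc}, $A(0)$ is invertible.

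Thus the cones of directions of lines on the fibres of $\Xc$ remain projectively equivalent to $C$ at the very general point $x$, and hence near $x$. Write $S=G/P$. Lemma \ref{cone} gives meromorphic vector fields on $\Xc$, holomorphic at $x$, whose restrictions to $X$ form a Lie algebra isomorphic to $\mathfrak g$, with isotropy algebra $\mathfrak p$ at $x$. They have no pole along $X$, so they are holomorphic everywhere. The simply connected group $G$ therefore acts on $X$, with an open orbit isomorphic to $G/P$. This orbit is compact, so it is $X$.
\end{proof}

\subsection{Conclusion}

Suppose that $X\not\simeq S$. There is a family of lines by Proposition \ref{lines}, and it is not regular by Proposition \ref{regular}. So $X$ has an irregular plane, and Proposition \ref{plane}(c) gives Theorem \ref{main}(a).

For $\Gr(3,6)$ and $\Sb_5$ we have $j=2$, so the second alternative is impossible. It remains to treat the Cayley plane.

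\section{The Cayley plane}

Here $S=E_6/P_1$, so $j=3$, and $C=\Sb_5\subset\Pb^{15}$ has dimension $10$ and degree $12$. We suppose that $X\not\simeq S$. Then no family of lines is regular. We will show that $\Lc_0$ is a union of affine spaces, and reach a contradiction by counting them.

\subsection{The components of $\Lc_0$}

\begin{lem}\label{many}
Let $L$ be a component of $\Lc_0$, and let $v\in L$ be general. The closure of $\tau(L)$ is a linear space $P\simeq\Pb^{10}$. A nonempty open set of lines of $P$ through $\tau(v)$ comes from irregular planes in which $v$ lies.
\end{lem}

\begin{proof}
The line $v$ is the restriction of an irregular plane to a line $\ell\subset\Pb^2$. Let $g:\Sigma\to X$ be the minimal resolution of this plane. Its last exceptional curve $E$ is not contracted, and it has degree zero.

By Proposition \ref{plane}(a), $g^*h$ is the class of a line of $\Pb^2$. So Riemann--Roch and (\ref{chern}) give
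$$\chi(\Sigma,g^*T_\Xc)=n+1+3r/2+\kappa .$$
Moreover $H^2(\Sigma,g^*T_\Xc)=0$, by Serre duality and restriction to a general line. Deform $g$ as a map to $\Xc$, letting the centre of the last blow-up move. We obtain a space of dimension at least $n+3+3r/2+\kappa$. The curve $E$ persists and keeps degree zero, so all these maps have values in $X$. They define distinct irregular planes.

The space of maps $\ell\to X$ has dimension $n+r$ at $v$, and the projective transformations fixing $\ell$ pointwise form a group of dimension $3$. So, up to reparametrization, $v$ lies in a family of irregular planes of dimension at least $r/2+\kappa=9$.

Such a plane is determined by the line that it traces in $\Pb(T_xX)$, because $\tau$ is an immersion at $v$. These lines pass through $\tau(v)$ and lie in the closure of $\tau(L)$. They fill an open subset of the $10$-dimensional projective tangent space of $\tau(L)$ at $\tau(v)$. The lemma follows.
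\end{proof}

Let $L_1,L_2,\dots$ be the components of $\Lc_0$, and $P_i$ the corresponding linear spaces.

\begin{lem}\label{affine}
The map $\tau$ is an isomorphism of $L_i$ onto the complement of a hyperplane $H_i\subset P_i$. Moreover
\begin{equation}\label{cover}
\bigcup_iP_i=\bigcup_i(P_i\setminus H_i).
\end{equation}
\end{lem}

\begin{proof}
Keep the notation of Lemma \ref{many}. The point $\tau(v)$ is general, so by Bertini's theorem the preimage in $L$ of a general line through it has only one dominant component. A plane provides a rational section over that line. Hence $L\to P$ is birational.

The $c_i$ are thus rational functions on $P\cap\{\lambda\ne0\}$. A plane is a holomorphic immersion at $0$, so the $c_i$ have no pole on an open set of lines through $\tau(v)$. They therefore have no pole at all. By Lemma \ref{hartogs}, as in the proof of Lemma \ref{lift}, every line of $P$ through $\tau(v)$ now defines a plane.

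By Proposition \ref{plane}(a), the restriction of a plane to any line through $0$ has degree one. So for each $y\in P$, the germ with coefficients $c_i(y)$ is the germ of a line $\gamma(y)\in\Lc_0$. We have $\tau(\gamma(y))=y$, and $\gamma\circ\tau$ is the identity on $L$. Hence $P\subset\tau(\Lc_0)$, and $\tau$ embeds $L$ as a Zariski open subset of $P$.

Take a line of $P$ through $\tau(v)$. A point $y$ on it is outside $\tau(L)$ exactly when the associated plane has an indeterminacy point on the line of $\Pb^2$ corresponding to $y$. By Proposition \ref{plane}(b), there is at most one such $y$. By Lemma \ref{many}, there is one for an open set of lines. So $P\setminus\tau(L)$ is a hyperplane. Finally, the inclusions $P_i\subset\tau(\Lc_0)$ give (\ref{cover}).
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Fix an index $i_0$, and put $W_0=P_{i_0}$ and $W_1=H_{i_0}$. Given $W_l$, choose by (\ref{cover}) an index $i_l$ such that $P_{i_l}\setminus H_{i_l}$ contains the general point of $W_l$, and put $W_{l+1}=W_l\cap H_{i_l}$. Then $W_l$ is a linear space of dimension $10-l$. It lies in $H_{i_0},\dots,H_{i_{l-1}}$ but not in $H_{i_l}$. So we obtain eleven components $L_{i_0},\dots,L_{i_{10}}$ whose hyperplanes are pairwise distinct.

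The cycle $\Nc_0$ has degree $12$. It is connected in codimension one: a general linear section of $\Nc$ of codimension $9$ is a normal surface with connected general fibre, hence with connected special fibre.

Since $\tau$ is an immersion along $L_i$, the map $\Lc\to\Nc$ is a local isomorphism there. So the closure of $L_i$ in $\Nc_0$ meets the other components only above $H_i$. No two of our eleven components can then meet in codimension one. There is therefore exactly one more component $R$ of $\Nc_0$. It has degree one, and it meets each of the eleven in codimension one.

In particular $R$ does not come from $\Lc_0$, so $\Lc_0$ has exactly eleven components. The image of $R$ is a linear space $P\simeq\Pb^{10}$ which contains all the $H_i$.

The space $P_{i_1}$ contains the distinct hyperplanes $H_{i_0}$ and $H_{i_1}$, so $P_{i_1}=P$. Starting again from $i_1$ gives a second component whose image is dense in $P$. On the other hand, if $P_i=P_l\neq P$, then $H_i=P_i\cap P=H_l$, so $i=l$.

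Thus $P$ is the only linear space dominated by two components of $\Lc_0$. This characterization is algebraic in $x$, so $P$ defines a meromorphic distribution of rank $11$ on $X$. It coincides with $\operatorname{Osc}$ on some family of lines. Since $11<16$, this contradicts Lemma \ref{osc}. Hence $X\simeq E_6/P_1$. \qed

\appendix
\section{Appendix}

We prove the two extension statements used above.

\begin{lem}\label{hartogs}
Let $T$ and $Y$ be complex manifolds, and let $g:T\times\Pb^1\dashrightarrow Y$ be meromorphic. Suppose that $g$ is holomorphic near $T^\circ\times\{0\}$, for a dense open set $T^\circ\subset T$. Suppose also that $g(\cdot,0)$ extends holomorphically to $T$, and that so do the Taylor coefficients of $g$ at $w=0$ in local coordinates on $Y$. Then $g$ is holomorphic near $T\times\{0\}$.
\end{lem}

\begin{proof}
At a point of $T\times\{0\}$, the Taylor series defines a formal map to $Y$. It satisfies the local equations of the graph $\Gamma$ of $g$, since it does so over $T^\circ$. Its graph is smooth and has the dimension of $\Gamma$, so it is a branch of the completion of $\Gamma$. The branches of the completion of an analytic germ are the completions of its branches. The formal map therefore converges, and it extends $g$.
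\end{proof}

The next lemma is a local form of the argument of \cite[\S1]{HM1}.

\begin{lem}\label{cone}
Let $Z=G/P$ be an irreducible Hermitian symmetric space of rank at least two, where $\mathfrak g$ is the Lie algebra of all its vector fields. Let $U\to\Delta$ be a submersion, and let $y\in U_0$. Let $\phi:U\dashrightarrow Z$ be a meromorphic map which is a local isomorphism on each $U_t$ with $t\ne0$. Suppose that the varieties of directions of lines extend near $y$ to a family of projectively equivalent varieties.

Let $\mathfrak h$ be the set of meromorphic families of elements of $\mathfrak g$ which induce vector fields holomorphic at $y$. Then $\mathfrak h/t\mathfrak h\simeq\mathfrak g$, with isotropy algebra $\mathfrak p$ at $y$. Moreover, after composition with an automorphism of $Z_\K$, the map $\phi$ gives a local isomorphism $U\to Z\times\Delta$ at $y$.
\end{lem}

\begin{proof}
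Write $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$. The algebra $\mathfrak g_0$ consists of the infinitesimal linear automorphisms of the cone of directions of lines. Its first prolongation is $\mathfrak g_1$, and its second prolongation is zero \cite{KN}.

An element of $\mathfrak h$ is determined by its $2$-jet along a section through $y$. So $\mathfrak h$ is a free $\C\{t\}$-module of rank $\dim\mathfrak g$. The quotient $\mathfrak h_0=\mathfrak h/t\mathfrak h$ is an algebra of vector fields on $U_0$ preserving the cones. Filter it by order of vanishing at $y$. Taking leading terms embeds the associated graded algebra in $\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$, and the dimensions are equal. The filtration is split by an element whose linear part is the identity. Hence $\mathfrak h_0\simeq\mathfrak g$, with isotropy algebra $\mathfrak p$.

Semisimple Lie algebras are rigid, so $\mathfrak h\simeq\mathfrak g\otimes\C\{t\}$. Sending a point near $y$ to its isotropy algebra gives a holomorphic map to $G/P$. This map is equivariant, so it is a local isomorphism on each fibre. For $t\ne0$ it differs from $\phi$ by an automorphism of $Z$ depending meromorphically on $t$.
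\end{proof}

\end{document}
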